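\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\F{\mathbb F}
\def\C{\mathbb C}
\def\E{\mathsf E}
\def\T{\mathsf T}
\def\Ex{\mathbb E}
\def\Pb{\mathbb P}
\def\HH{\mathbf H}
\def\II{\mathbf I}
\def\B{\mathcal B}
\def\eps{\varepsilon}

\begin{document}

\title{\bf Higher energies and the sum--product problem\\ in an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center} Abstract \end{center}

{\it\small
We prove that $\max\{|A+A|,|AA|\}\gg |A|^{529/382-\eps}$ for every finite set $A$ of complex numbers, or of Laurent series over a fixed finite field. Here $529/382=1.3848\ldots$ In the same fields we obtain the sharp inequalities $|A+A||AAA|\gg|A|^{3-\eps}$ and $|A+A||A/A|\gg|A|^{3-\eps}$. All three estimates extend to every field, with a loss that measures how much of $A$ comes from a finite subfield. The proofs rest on bounds for restricted multiplicative energies of order three, which we derive from the product formula and entropy.
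}

\section{Introduction}

Let $\F$ be a field and let $A\subseteq\F^*$ be a finite set. It has two {\it multiplicative energies} of order three,
$$
\E_3^\times(A)=\sum_t|A\cap tA|^3,\qquad
\T_3^\times(A)=|\{a_1a_2a_3=b_1b_2b_3 : a_i,b_i\in A\}|\,.
$$
Higher energies were studied systematically by Schoen and Shkredov \cite{ss}. One of their main uses is the problem of Erd\H os and Szemer\'edi \cite{es}, which asks for the best exponent $\gamma$ in $\max\{|A+A|,|AA|\}\gg|A|^{\gamma-\eps}$.

For real sets Elekes \cite{el} proved $|A+A||AA|\gg|A|^{5/2}$, and Solymosi \cite{so} obtained $\gamma\ge4/3$. Higher energies gave a series of improvements \cite{ks,rs,bl,cu}, the latest being $\gamma\ge135/101=1.3366\ldots$ \cite{zwz}. On the other hand, $\gamma<2$ for the reals and for function fields \cite{bssz}. For $\F_q((t))$ Bloom and Jones \cite{bj} proved $\gamma\ge6/5$. Arguments that use order are not available there, and Lewko's incidence theorem \cite{le} gives nothing when the characteristic is bounded.

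We treat all fields together. In characteristic $p$ let $\F_0\subseteq\F$ be the subfield of elements algebraic over $\F_p$, and for a subset $S$ of the projective line put
$$
\kappa(S)=\max_{g\in PGL_2(\F)}|S\cap g(\F_0\cup\{\infty\})|\,.
$$
In characteristic zero put $\kappa(S)=1$. Thus $\kappa\le q+1$ in $\F_q((t))$. With $\Sigma=\kappa(A)|A+A|$, our main results (Theorems \ref{t:sharp} and \ref{t:main}) are
\begin{equation}\label{f:results}
\Sigma^{147}|AA|^{235}\gg_\eps|A|^{529-\eps},\qquad
\Sigma\,|AAA|\gg_\eps|A|^{3-\eps},\qquad
\Sigma\,|A/A|\gg_\eps|A|^{3-\eps}.
\end{equation}
The first gives $\gamma\ge529/382$ in $\C$ and in $\F_q((t))$. The other two are sharp up to $\eps$ for geometric progressions and for finite subfields.

After fixing notation, we show in section \ref{s:det} that the determinant takes almost as many values as possible on any dense set of pairs of vectors. This is the only place where arithmetic is used.

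In section \ref{s:structure} we cut an arbitrary set into pieces. Each piece has almost no effect when it multiplies a certain large set, while a typical product or quotient almost determines the pieces of its factors.

In section \ref{s:energy} we combine these facts. We bound the parts of $\E_3^\times(A)$ and $\T_3^\times(A)$ which respect the pieces by about $|A|^2\Sigma$ and $|A|^3\Sigma$, and we save a further power when two variables are confined to a sparse graph. The last section contains the proof of (\ref{f:results}).

\section{Notation}

Logarithms are natural, and $\ll$, $\gg$ are Vinogradov's symbols. We write $\HH$ for Shannon entropy, $\II$ for mutual information, and $\mathsf h(u)=-u\log u-(1-u)\log(1-u)$. If $X,Y,Z$ are independent elements of a multiplicative abelian group, then
\begin{equation}\label{f:KV}
\HH(XYZ)-\HH(YZ)=\II(X;XYZ)\le\II(X;XY)=\HH(XY)-\HH(Y)\,,
\end{equation}
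see \cite{kv}.

For $x,y\in\F^2$ put $[x,y]=x_1y_2-x_2y_1$. The {\it direction} of a nonzero vector is its image in the projective line. Let $P,Q$ be finite sets of nonzero vectors. An {\it edge} is a pair $(x,y)\in P\times Q$ with $[x,y]\ne0$. A {\it row fibre} consists of all edges with given $x$ and given $[x,y]$. A {\it column fibre} consists of all edges with given $y$ and given $[x,y]$. Row and column fibres are counted separately. Within a row fibre the vectors $y$ have distinct directions, and similarly for columns.

\section{Values of the determinant}\label{s:det}

The plan of this section comes from the proof of the weak pinned distance theorem \cite{oa}: pass to an extremal configuration, and use the product formula to show that its fibres are equidistributed. Here we must also control the lengths of the vectors. For this we maximize over weighted graphs, which yields the inequality in Lemma \ref{l:ext}(iv).

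\begin{theorem}\label{t:det}
For every $c\in(0,1)$ there is $C=C(c)$ with the following property. Let $P,Q\subseteq\F^2\setminus\{0\}$ be finite, let $N=|P||Q|$, and let $\kappa$ be the value of $\kappa(\cdot)$ on the set of directions of $P\cup Q$. Then any set of $\beta N$ edges meets at least $\beta^CN^{1-c}/(C\kappa)$ fibres.
\end{theorem}

For $0<\tau<1$ put
$$
r=1/\tau,\qquad\sigma=1-\tau+c\tau,\qquad\eta=\exp(-\tau^{-2}),\qquad\Lambda=\exp(\tau^{-3})\,.
$$
For a function $G\ge0$ on the edges let $M(G)=(\sum_f\max_{e\in f}G(e)^r)^\tau$, the sum being over all fibres. It is enough to find $\tau=\tau(c)$ for which
\begin{equation}\label{f:weighted}
\|G\|_1\le\Lambda\kappa^\tau N^\sigma M(G)
\end{equation}
always holds, since we may then take $G$ to be a characteristic function.

Suppose that (\ref{f:weighted}) fails for a sequence $\tau\to0$. In this section $o(\cdot)$ refers to that sequence, and implied constants depend only on $c$. Keeping $\kappa$ fixed, we replace $P,Q$ by subsets and choose $G$ so that $\|G\|_1/(N^\sigma M(G))$ is maximal. Normalize $\|G\|_1=1$, so that $M:=M(G)<\Lambda^{-1}\kappa^{-\tau}N^{-\sigma}$. Let $\mu_P,\mu_Q$ be the uniform probability measures. Every $G'\ge0$ supported on the edges of $U\times V$ satisfies
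\begin{equation}\label{f:max}
\|G'\|_1\le\frac{M(G')}{M}\,(\mu_P(U)\mu_Q(V))^\sigma .
\end{equation}

We regard $P,Q$ as disjoint and put $\mu=(\mu_P+\mu_Q)/2$. Let $S$ be the set of their directions. A subset of $S$ is identified with the set of vectors having these directions. Let $(X,Y)$ have law $G$. Let $\nu$ be the law of $Y$ given the row fibre, and let $Y'$ be a second, conditionally independent sample from $\nu$. Define $\nu'$ and $X'$ in the same way from the column fibre. Put $\alpha=1/(\Lambda\kappa N^c)$.

\begin{lemma}\label{l:ext}
The following statements hold, as do those with $P$ and $Q$ interchanged.

{\rm(i)} Let $\mathcal E\subseteq U\times V$ be a set of edges, and let $z$ be the sum of $G(f)$ over the fibres meeting $\mathcal E$. Then $G(\mathcal E)\le\min(1,z)^\tau(\mu_P(U)\mu_Q(V))^\sigma$.

{\rm(ii)} The law of $Y$ is at least $\sigma\mu_Q$ pointwise. If $|a|,|b|\le1$, then $\Ex\,a(X)b(Y)=\mu_P(a)\mu_Q(b)+O(\tau)$.

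{\rm(iii)} For $s\in S$ we have $\mu_Q(s)\le2\alpha$ and $\Pb(Y\in s)\le2/\Lambda$. Also $\Pb(Y=Y')\le2/\Lambda$.

{\rm(iv)} If $\varphi$ is a real function on $Q$ and $m$ is a median of $\varphi(Y)$, then $\Ex|\varphi(Y)-m|\ll\Ex|\varphi(Y)-\varphi(Y')|$.
\end{lemma}

\begin{proof}
Put $\pi_f=\max_{e\in f}G(e)^r/M^r$. Multiplying $G$ by $1-u$ on $f$ and using (\ref{f:max}), we get $1-uG(f)\le(1-\pi_f+\pi_f(1-u)^r)^\tau$. Letting $u\to0$ gives $\pi_f\le G(f)$. Now (i) is (\ref{f:max}) for the restriction of $G$ to $\mathcal E$.

By (i), $\Pb(Y\ne y)\le(1-1/|Q|)^\sigma\le1-\sigma/|Q|$. Since $u^\sigma\le u+\tau$ on $[0,1]$, we also have $G(U\times V)\le\mu_P(U)\mu_Q(V)+\tau$. The three complementary rectangles give the reverse inequality with error $3\tau$. Integration over level sets completes (ii).

If $e\in f$ and $G(e)\ge1/(\Lambda N)$, then $G(f)\ge(G(e)/M)^r\ge G(e)/\alpha$, because $\sigma r=r-1+c$. The remaining edges have total mass at most $1/\Lambda$. Hence $\Pb(Y=Y')\le\alpha+1/\Lambda$. A row fibre has at most one edge with $y\in s$, so
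$$
\sigma\mu_Q(s)\le\Pb(Y\in s)\le\alpha+\mu_Q(s)/\Lambda\,,
$$
and (iii) follows.

Finally, let $Q=V_1\sqcup V_2$ with both parts nonempty, and put $g_i=\Pb(Y\in V_i)$, $\theta_i=\nu(V_i)$. Let $G_i$ equal $G\theta_i^\tau$ on $P\times V_i$ and zero elsewhere. Looking at each fibre separately, we see that $M(G_1)^r+M(G_2)^r\le M^r$. By (\ref{f:max}) and Jensen's inequality,
$$
1\ge\sum_i\frac{\|G_i\|_1^r}{\mu_Q(V_i)^{\sigma r}}
\ge\sum_ig_i\exp\Big(\sigma r\log\frac{g_i}{\mu_Q(V_i)}-c\log g_i+\Ex(\log\theta_i\mid Y\in V_i)\Big).
$$
Apply Jensen's inequality again. Relative entropy is nonnegative, so
$$
c\,\mathsf h(g_1)\le\Ex\,\mathsf h(\theta_1)\le\mathsf h(\Ex\min(\theta_1,\theta_2))\,.
$$
As $u\to0$, the ratio $\mathsf h(ug)/\mathsf h(g)$ tends to zero uniformly in $g\le1/2$. Therefore
$$
\Pb(Y\in V_1,Y'\in V_2)=\Ex\,\theta_1\theta_2\gg\min(g_1,g_2)\,.
$$
Take $V_1=\{\varphi>u\}$ and integrate over $u$ to get (iv).
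\end{proof}

We may assume that $\F$ is generated by the coordinates of our vectors. In characteristic zero we may even assume that it is a number field. Indeed, by the Nullstellensatz there is a specialization to $\overline{\mathbb Q}$ which keeps finitely many prescribed nonzero elements nonzero, and so preserves edges and fibres.

In characteristic $p$ we have $|S|\ge1/(2\alpha)>\kappa$, so some four directions have cross-ratio outside $\F_0$. In particular $\F$ is infinite. We use as places the prime divisors of a normal projective model of $\F$.

In both cases we have absolute values $|\cdot|_v$ and weights $n_v>0$ such that
$$
\sum_vn_v\log|w|_v=0\qquad(w\in\F^*),
$$
with finitely many nonzero terms \cite[Chapter 1]{bg}. In characteristic $p$ all the terms vanish only when $w\in\F_0$. Put $\zeta_v=1$ if $v$ is archimedean and $\zeta_v=0$ otherwise.

\begin{lemma}\label{l:cells}
For each $v$ there is a real function $\varphi_v$ on $P\sqcup Q$, equal to zero for almost all $v$, such that
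$$
\rho_v(x,y)=\varphi_v(x)+\varphi_v(y)-\log|[x,y]|_v\in[0,\infty]
$$
depends only on directions. There is also a measure $\lambda_v$ on a family of {\rm cells}, each of which specifies a set $C\subseteq S$ and a depth $d(C)\ge0$. With $B(s,D)=\{s'\in S:\rho_v(s,s')\ge D\}$, they satisfy:

{\rm(a)} $\rho_v(s,s')=\lambda_v\{C\ni s,s'\}$ for $s\ne s'$, and $\rho_v\ge d(C)$ on $C\times C$;

{\rm(b)} $\mu(C)\le3/4$;

{\rm(c)} $\rho_v(s,s'')\ge\min(\rho_v(s,s'),\rho_v(s',s''))-\zeta_v$;

{\rm(d)} $\lambda_v\{C\ni s: d(C)\le D+L,\ C\not\supseteq B(s,D)\}\ll L+\zeta_v$ for all real $D$ and $L\ge0$; in particular $\lambda_v\{C\ni s:d(C)\le L\}\ll L+\zeta_v$;

{\rm(e)} given $C'$, the cells of depth at most $d(C')$ which meet $C'$ without containing it have measure $O(\zeta_v)$;

{\rm(f)} the cells cut out at most $(m+1)^4$ subsets from any $m$ directions.
\end{lemma}

\begin{proof}
Choose a basis in which no first coordinate vanishes, and identify the direction of $x$ with $x_2/x_1$.

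Let $v$ be non-archimedean. Among the discs $|s-a|_v\le R$ with $a\in S$ and measure greater than $1/2$, take one of least radius. Then $R>0$. Put
$$
\varphi_v(x)=\log\big(|x_1|_v\max(|x_2/x_1-a|_v,R)/\sqrt R\big).
$$
This vanishes if all first coordinates and all nonzero differences of directions are units. The function $e^{-\rho_v}$ is the chordal metric in an affine coordinate for which our disc is the unit disc. It is an ultrametric bounded by $1$.

The cells of depth $d>0$ are the classes of the relation $\rho_v\ge d$, and $\lambda_v$ is Lebesgue measure in $d$ times counting measure. A cell lies either outside our disc or in a smaller one, which gives (b). The other claims hold because the partitions are nested.

Let $v$ be archimedean. Identify the complex projective line with the unit sphere, so that $|[x,y]|/(\|x\|\|y\|)=\sin(\psi/2)$, where $\psi$ is the angular distance. By the centerpoint theorem \cite[Chapter 1]{ma} there is a point $o$ such that every closed half-space containing it has measure at least $1/4$. The atoms are small, so $o$ lies in the open ball. The group $SL_2(\C)$ acts on the ball by projective maps, transitively on its interior. Choose $g$ moving $o$ to the centre, move the directions by $g$, and put $\varphi_v(x)=\log\|gx\|$.

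The cells are the open caps with centre $\xi$ and angular radius $\vartheta<\pi/2$. Their depth is $-\log\sin\vartheta$, and $d\lambda_v=d\xi\,d\vartheta/(\pi\sin^3\vartheta)$. Put $\Phi(t)=\int_0^t(1-u^2)^{-2}du$. In cylindrical coordinates about the axis perpendicular to $s,s'$,
$$
\lambda_v\{C\ni s,s'\}=\frac2\pi\int_{\psi/2}^{\pi/2}\!\int_{-1}^1\Phi(\sqrt{1-z^2}\cos b)\,dz\,db
=\int_{\psi/2}^{\pi/2}\cot b\,db=-\log\sin\frac\psi2\,.
$$
This gives (a). Claims (b) and (c) follow from the choice of $o$ and the triangle inequality. Claim (f) is the usual bound for half-spaces \cite[Chapter 10]{ma}.

Fix a cap of radius $u$. The caps of radius $\vartheta\ge u$ which meet it without containing it have centres in a set of area $O(u\vartheta)$. Their total measure is therefore $O(1)$, which proves (e). In (d) we may assume $D\ge0$, and $B(s,D)$ comes from a closed cap of radius $u\asymp e^{-D}$. Caps with $\vartheta\ge u$ contribute $O(1)$ as before. Caps containing $s$ with $e^{-D-L}\le\vartheta<u$ contribute $O(L+1)$.
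\end{proof}

For $E\subseteq S$ let $\omega(E)$ be the sum of $\mu(s)\mu(s')$ over ordered pairs of distinct elements of $E$. Put
$$
H_v=\Ex\rho_v(X,Y)+\int\omega(C)\,d\lambda_v
=\int G(C\times C)\,d\lambda_v+\sum_{s\ne s'}\mu(s)\mu(s')\rho_v(s,s')\,.
$$
Covering the sphere by boundedly many small caps shows that $H_v\gg\zeta_v$. Call a cell {\it heavy} if $\mu(C)\ge\eta$ and {\it light} otherwise. Since $\alpha=o(\eta)$, heavy cells satisfy $\omega(C)=(1+o(1))\mu(C)^2$.

\begin{lemma}\label{l:light}
Uniformly in $v$,
$$
\int_{\rm light}G(C\times C)\,d\lambda_v=o(H_v),\qquad
\int_{\rm heavy}G(C\times C)\,d\lambda_v\le\int_{\rm heavy}\omega(C)\,d\lambda_v+o(H_v).
$$
\end{lemma}

\begin{proof}
We may assume that $H_v>0$, and consider only cells with $\omega=\omega(C)>0$. If $\mu(C)>\tau$, then $G(C\times C)\le\mu(C)^{2\sigma}\le(1+o(1))\omega$. So let $\mu(C)\le\tau$.

Let $E^\circ$ denote $E$ with one heaviest direction removed. Then $\mu(E)\mu(E^\circ)\le\omega(E)$, and the edges of $E\times E$ are covered by $E\times E^\circ$ and $E^\circ\times E$. Hence
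\begin{equation}\label{f:square}
G(E\times E)\le8\,\omega(E)^\sigma .
\end{equation}
If $\mu(C)\ge4\alpha$, then $\omega\ge\mu(C)^2/2$. Otherwise $\mu(C)<N^{-c}$ and $\omega\ge\mu(C)/(2N)$. In both cases
\begin{equation}\label{f:poly}
\mu(C)\le\omega^{c/3}.
\end{equation}

For $y\in Q$ let $L(y)$ be the distance from $\varphi_v(y)$ to a fixed median of $\varphi_v(Y)$. Define $L$ on $P$ likewise. We have $\varphi_v(Y)-\varphi_v(Y')=\rho_v(X,Y)-\rho_v(X,Y')$. So parts (iv) and (ii) of Lemma \ref{l:ext} give
\begin{equation}\label{f:L}
\Ex L(X)+\Ex L(Y)+\mu(L)\ll H_v\,.
\end{equation}
Put $\ell=\ell(C)=H_v\,\mu(C)\,\omega^{c/2-1}$. Call a vector $z\in C$ {\it good} if
$$
\omega\big(B(z,\,d(C)-2\max(\ell,L(z))-\zeta_v)\big)\le2\omega\,,
$$
and {\it bad} otherwise.

{\it Edges with two good ends.} Let $\mathcal E$ be the set of such edges in $C\times C$. Let $C^+\supseteq C$ be the ball displayed above for a good vector with the largest $L$. Suppose that $(x,y)\in\mathcal E$ and that $(x,y')$ is in the same row fibre. Then $\rho_v(x,y')\ge d(C)-L(y)-L(y')$. By (c), either $y'\in C^+$ or $L(y')>\ell$. The same holds for columns.

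By (\ref{f:L}), the set $\{L>\ell\}$ has measure $O(\omega^{1-c/2}/\mu(C))$. Using (\ref{f:square}) and Lemma \ref{l:ext}(i), we find that the fibres meeting $\mathcal E$ have total mass
$$
O\big(\omega^\sigma+\omega^{(1-c/2)\sigma}\big)\le\omega^{1-3c/4}.
$$
Apply Lemma \ref{l:ext}(i) to $\mathcal E$, either in $C\times C$ or in the two rectangles used for (\ref{f:square}). We obtain
$$
G(\mathcal E)\le\omega^{\tau-3c\tau/4}\min\big(\mu(C)^{2\sigma},\,8\omega^\sigma\big).
$$
For heavy cells this is at most $(1+o(1))\omega$. For light cells it is at most $8\eta^{c\tau/2}\omega=o(\omega)$.

{\it Edges with a bad end.} It remains to show that these contribute $o(H_v)$. For $s\in S$, $u>0$ and $L'\ge0$ we have
\begin{equation}\label{f:count}
\lambda_v\{C\ni s: u<\omega(C)\le2u,\ \omega(B(s,d(C)-L'))>2\omega(C)\}\ll L'+\zeta_v\,.
\end{equation}
Indeed, if there are such cells, let $D$ be the largest number with $\omega(B(s,D))>2u$. The cells have depth at most $D+L'$ and do not contain $B(s,D)$, so (d) applies. Below, $u$ runs over the powers of two not exceeding $\tau^2$.

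Suppose first that $C$ has a bad vector with $L\le\ell$. By (c), $\omega(B(s,d(C)-2\ell-2\zeta_v))>2\omega$ for every $s\in C$. Consider such cells with $u<\omega\le2u$ and $\mu(C)\asymp w$. Here $\sqrt u\ll w\le1$, so there are $O(\log(1/u))$ dyadic choices of $w$. Averaging (\ref{f:count}) over $s$ shows that these cells have measure
$$
\ll(H_vwu^{c/2-1}+\zeta_v)/w\ll H_vu^{c/2-1}.
$$
By (\ref{f:square}) their whole contribution is $\ll H_v\sum_uu^{c/2-\tau}\log(1/u)=o(H_v)$.

Now let $T_C$ be the set of bad vectors of $C$ with $L>\ell$. The edges of $C\times C$ with an end in $T_C$ have mass
$$
\ll(\mu(C)\mu(T_C))^\sigma\le\omega^{2\sigma}+\mu(C)\mu(T_C)\omega^{-2\tau}\le\omega^{3/2}+\mu(T_C)\,\omega^{c/4},
$$
by (\ref{f:poly}). The first term integrates to $o(H_v)$. For the second we use (\ref{f:count}) at each vector $z$, with $L'=2L(z)+\zeta_v$, and then (\ref{f:L}). Its integral is $\ll H_v\sum_uu^{c/4}=o(H_v)$.
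\end{proof}

Next we use the product formula. Put
$$
V_v=\int_{\rm heavy}\Ex\big[(\nu(C)-\mu(C))^2+(\nu'(C)-\mu(C))^2\big]\,d\lambda_v\,.
$$

\begin{lemma}\label{l:place}
There is a place $v$ with $\Ex\rho_v(X,Y)\ge H_v/4>0$ and $V_v=o(H_v)$.
\end{lemma}

\begin{proof}
Let $H=\sum n_vH_v$ and $H'=\sum n_v\Ex\rho_v(X,Y)$. In characteristic zero $H>0$, because there is an archimedean place. In characteristic $p$, if $H=0$, then every $\rho_v$ vanishes on distinct directions. All cross-ratios would then lie in $\F_0$, which we have excluded.

Put $h=\sum n_v\varphi_v$. For non-parallel vectors the product formula gives
$$
\sum_vn_v\rho_v(x,y)=h(x)+h(y)\,.
$$
If $\min h=-b<0$, it follows that $h\ge b$ outside one direction. So by Lemma \ref{l:ext}(iii) the positive part $h^+$ satisfies $\Ex(h^+(X)+h^+(Y))=(1+o(1))H'$. By Lemma \ref{l:ext}(ii), $H-H'\le2\mu(h^+)\le(1+o(1))H'$. Thus $H'\ge(1/2-o(1))H$.

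Expand the squares in $V_v$. We have $\Ex\nu(C)^2=\Pb(Y,Y'\in C)$. After integration and summation over $v$, the event $Y\ne Y'$ contributes at most $2\Ex h^+(Y)$. The event $Y=Y'$ contributes $O(H\eta^{-2}/\Lambda)=o(H)$. The same holds for $\nu'$. The remaining terms are
$$
2\mu(C)^2-2\mu(C)\big(\Pb(X\in C)+\Pb(Y\in C)\big)\le-(4\sigma-2)\,\omega(C)\,.
$$
Hence, by Lemma \ref{l:light},
$$
\sum_vn_vV_v\le2H'-2\sum_vn_v\int_{\rm heavy}\omega\,d\lambda_v+o(H)\le\epsilon H
$$
for some positive $\epsilon=o(1)$. The places with $V_v>\sqrt\epsilon H_v$ contribute at most $\sqrt\epsilon H$ to $H'$. Those with $\Ex\rho_v<H_v/4$ contribute at most $H/4$. Some other place must make a positive contribution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:det}]
Take the place from Lemma \ref{l:place} and write $H=H_v$, $\lambda=\lambda_v$, $\rho=\rho_v(X,Y)$. Let $a$ be $\varphi_v(Y)$ minus its median, and let $b=\rho-a$. Then $a$ is a function of the column fibre, $b$ is a function of the row fibre, and $\Ex|a|+\Ex|b|\ll H$ by (\ref{f:L}).

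Put $\chi_C=1_C-\mu(C)$. If $F_C$ is a function of the row fibre, then by the Cauchy--Schwarz inequality
\begin{equation}\label{f:test}
\Big|\int_{\rm heavy}\Ex F_C\chi_C(Y)\,d\lambda\Big|^2\le o(H)\int_{\rm heavy}\Ex F_C^2\,d\lambda\,.
\end{equation}
The same holds for functions of the column fibre and $\chi_C(X)$.

For fixed $\gamma>0$ let $\B_\gamma=\{C:\mu(C)\ge\gamma\}$ and $\rho_\gamma=\lambda\{C\in\B_\gamma:X,Y\in C\}$. Note that $\rho_\gamma\le\lambda(\B_\gamma)\le2H/\gamma^2$. We claim that
\begin{equation}\label{f:big}
\Ex(\rho-\rho_\gamma)\ll\gamma H+o(H)\,.
\end{equation}
Light cells are covered by Lemma \ref{l:light}. Any cell containing $X$ and $Y$ has depth at most $\rho\le2\max(|a|,|b|)$. For $\eta\le\mu(C)<\gamma$ let $F_C$ indicate the event that $X\in C$ and $d(C)\le2|b|$, and put $F_C=0$ for other cells. By (d), $\int\Ex F_C\,d\lambda\ll H$. So (\ref{f:test}) gives $\int\Ex F_C1_C(Y)\,d\lambda\ll\gamma H+o(H)$. The case $d(C)\le2|a|$ is symmetric, and (\ref{f:big}) follows.

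Since $\Ex\rho\ge H/4$, we can fix $\gamma_0=\gamma_0(c)$ with $\lambda(\B_{\gamma_0})\ge H/8$. Put
$$
\Psi=\int_{\B_{\gamma_0}}\chi_C(X)\chi_C(Y)\,d\lambda\,,
$$
so that $|\Psi|\ll H$. We estimate $\Ex\Psi\rho_\gamma$ in two ways, for fixed $\gamma\le\gamma_0$.

Let $\bar a,\bar b$ be $a,b$ truncated at $\pm H/\gamma^3$. By (\ref{f:test}), $\Ex\Psi(\bar a+\bar b)=o(H^2)$. The sum $\bar a+\bar b$ lies in $[0,\rho]$, and it equals $\rho$ outside an event $\mathcal A$ of probability $O(\gamma^3)$. Thus $|\rho_\gamma-\bar a-\bar b|\le\rho-\rho_\gamma+\rho_\gamma1_{\mathcal A}$, and
\begin{equation}\label{f:upper}
|\Ex\Psi\rho_\gamma|\ll\gamma H^2+o(H^2)\,.
\end{equation}

On the other hand, put $\Delta=\mu_Q-\mu=\mu-\mu_P$. By Lemma \ref{l:ext}(ii),
\begin{equation}\label{f:lower}
\Ex\Psi\rho_\gamma=\int_{\B_{\gamma_0}}\int_{\B_\gamma}\big(\mu(\chi_C1_{C'})^2-\Delta(\chi_C1_{C'})^2\big)\,d\lambda(C')\,d\lambda(C)+o(H^2)\,.
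\end{equation}
We show that the term with $\Delta$ is $o(H^2)$ along a subsequence. Since $\Ex\nu(C)=\mu_Q(C)+O(\tau)$, we have $\int_{\B_\gamma}\Delta(C)^2d\lambda=o(H)$ for every fixed $\gamma$. It remains to treat $\Delta(C\cap C')$.

If $\zeta_v=o(H)$, then by (e) all pairs in $\B_\gamma^2$ outside a set of measure $o(H^2)$ are nested or disjoint, and the claim follows. Otherwise we may assume that $v$ is archimedean, that $H\asymp1$, and that $\mu$ and $\Delta$ converge weakly on the sphere. Note that $|\Delta|\le\mu$. Almost every cap has a boundary which is null for the limit of $\mu$. By Fatou's lemma the limit of $\Delta$ vanishes on almost every cap, so it is zero. Hence $\Delta(C\cap C')\to0$ for almost every pair. Also $d(C)\omega(C)\le H$ by (a), so $\B_\gamma$ stays inside a fixed set of finite measure. The claim follows by bounded convergence.

Finally, choose $C,C'$ independently from $\B_{\gamma_0}$ according to normalized $\lambda$, and choose $m$ independent directions according to $\mu$. By (f), the two cells agree on these directions with probability at least $(m+1)^{-4}$. Therefore $\mu(C\triangle C')\le\gamma_0/8$ with probability at least $(m+1)^{-4}-e^{-\gamma_0m/8}$, which is $\gg1$ for a suitable $m=m(c)$. For such pairs (b) gives
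$$
\mu(\chi_C1_{C'})=\mu(C\cap C')-\mu(C)\mu(C')\ge\gamma_0/8\,.
$$
So (\ref{f:lower}) is at least $(c_1-o(1))H^2$, where $c_1>0$ does not depend on $\gamma$. For small $\gamma$ this contradicts (\ref{f:upper}).
\end{proof}

\section{Long products and the structure of sets}\label{s:structure}

Let $A$ be a subset of a multiplicative abelian group, $|A|=n$. The variables $Y,Z,Y_1,Y_2,\dots$ are now independent and uniform on $A$, and $S_j=Y_1\cdots Y_j$. The next lemma combines the entropy increments of Kaimanovich and Vershik \cite{kv} with a fibring argument of the kind used in \cite{ggmt}.

\begin{lemma}\label{l:stable}
For $\beta>0$ and $l\ge1$ there is $j\le j(\beta,l)$ such that
$$
\II(Y;YS_{j-1}\mid YW)\le\beta\log n
$$
whenever $W$ is independent of $(Y,S_{j-1})$ and has the law of $1/Z$, or of $S_i$ with $0\le i\le l$.
\end{lemma}

\begin{proof}
By (\ref{f:KV}), $e(j)=\HH(S_j)/j$ is nonincreasing, and it lies in $[0,\log n]$. Take an integer $L\ge\max(l+1,2/\beta)$. Some bounded power $j$ of $L$ satisfies $e(j)-e(Lj)\le\beta\log n/(2L)$.

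Let $W_1,W_2,\dots$ be independent copies of $W$, and put $f(i)=\HH(S_i\mid Y_1W_1,\dots,Y_iW_i)$. The increments
$$
f(i)-f(i-1)=\II(Y_i;S_i\mid Y_1W_1,\dots,Y_iW_i)
$$
are nonincreasing, by the conditional form of (\ref{f:KV}). The $j$th increment is at least $\II(Y_j;S_j\mid Y_jW_j)$, because the discarded variables are independent of $(Y_j,W_j)$. With $W^*=W_1\cdots W_j$ we get
$$
j\,\II(Y;YS_{j-1}\mid YW)\le f(j)\le\HH(S_j\mid S_jW^*)=\HH(S_j)+\HH(W^*)-\HH(S_jW^*)\,.
$$
If $W$ has the law of $S_i$, the right side is at most $(i+1)j(e(j)-e(Lj))$. If $W$ has the law of $1/Z$, repeated use of (\ref{f:KV}) gives
$$
\HH(S_{Lj})\le\HH(S_{Lj}W^*)\le\HH(W^*)+L\big(\HH(S_jW^*)-\HH(W^*)\big).
$$
As $\HH(W^*)=je(j)$, the right side of the previous display is then at most $j(e(j)-e(Lj)+e(j)/L)$. Both bounds suffice.
\end{proof}

To obtain a partition we use the exponential representation of Li and El Gamal \cite{lg}, whose short proof we include.

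\begin{proposition}\label{p:pieces}
For $\delta>0$ there is $J=J(\delta)$ such that for all large $n$ the following holds. There are a nonempty set $R$ in the group with $|R|\le n^J$, a set $A'\subseteq A$ with $|A'|\ge n/2$, and a labelling $\theta$ of $A$ with two properties.

{\rm(a)} For each label $i$ there is a set $B_i$ with $|B_i|\le n^\delta|R|$, such that every $y\in A'$ satisfies $yr\in B_{\theta(y)}$ for at least $|R|/4$ elements $r\in R$.

{\rm(b)} After a proportion at most $1/1000$ of its domain is removed, each of the maps
$$
(\theta(y),\theta(z),y/z),\qquad(\theta(y),\theta(z),yz),\qquad(\theta(x),\theta(y),\theta(z),xyz)
$$
on $A^2$ or $A^3$ takes at most $n^\delta|A/A|$, $n^\delta|AA|$, $n^\delta|AAA|$ values, respectively.
\end{proposition}

\begin{proof}
Let $\beta$ be a small absolute multiple of $\delta$. Lemma \ref{l:stable} gives a variable $\Theta=YS_{j-1}$ with $\II(Y;\Theta\mid YW)\le\beta\log n$ for $W$ distributed as $1/Z$, $S_1$ or $S_2$. A second application, with $l=j$, gives an independent product $R_0$ of at most $J$ uniform elements of $A$ with $\II(Y;YR_0\mid\Theta)\le\beta\log n$.

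Put $p(t|y)=\Pb(\Theta=t\mid Y=y)$. Let $E=(E_t)$ be independent exponential variables of mean one, and let $\theta(y)$ minimize $E_t/p(t|y)$. Then $(Y,\theta(Y))$ has the law of $(Y,\Theta)$. Hence
$$
\HH(YR_0\mid\theta(Y),E)-\HH(R_0)\le\beta\log n\,.
$$

Fix a value of $YW$, and let $q$ be the conditional law of $\Theta$. Let $\iota$ be the position of $\theta(Y)$ when the labels are ordered by $E_t/q(t)$. Condition on $Y=y$ and $\theta(y)=t$. Then $m=E_t/p(t|y)$ and the variables $E_s-mp(s|y)$, $s\ne t$, are independent exponentials of mean one. So $s$ precedes $t$ with probability at most $q(s)p(t|y)/q(t)$, and the conditional mean of $\iota$ is at most $1+p(t|y)/q(t)$. Averaging, we get $\Ex\log\iota\le\II(Y;\Theta\mid YW)+1$. Since $\HH(\iota)\le2\Ex\log\iota+1$, it follows that
$$
\HH(\theta(Y)\mid YW,E)\le2\beta\log n+3\,.
$$

Thus we can fix $E$ so that $\II(Y;YR_0\mid\theta(Y))$ and the three quantities $\HH(\theta(Y)\mid YW)$ are all $O(\beta\log n)$. In each map of (b), the labels then have entropy $O(\beta\log n)$ given the last coordinate. By Markov's inequality their conditional probability is at least $n^{-\delta}$ outside a proportion $1/1000$ of the domain. This proves (b).

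Divide the values of $R_0$ into $O_J(\log n)$ sets according to the dyadic size of their probabilities. Conditioning on the set increases $\II(Y;YR_0\mid\theta(Y))$ by $O_J(\log\log n)$ on average. So for one such set $R$ the conditioned variable $R_1$ satisfies
$$
\HH(YR_1\mid\theta(Y))\le\log|R|+O(\beta\log n)\,.
$$
All probabilities of $R_1$ are at most $2/|R|$. The same is then true of the law $p_i$ of $YR_1$ given $\theta(Y)=i$. Put $B_i=\{p_i\ge n^{-\delta}/|R|\}$. Markov's inequality for the nonnegative variable $\log(2/(|R|p_{\theta(Y)}(YR_1)))$ gives $\Pb(YR_1\in B_{\theta(Y)})\ge3/4$. At least half of the elements $y$ therefore satisfy $\Pb(yR_1\in B_{\theta(y)})\ge1/2$, and we let them form $A'$.
\end{proof}

\section{Bounding energies in terms of $|A+A|$}\label{s:energy}

For real sets the Szemer\'edi--Trotter theorem bounds $\E_3^\times(A)$ by about $|A||A+A|^2$; compare \cite{ss}. The theorem of Cushman, Demeter and Wu \cite{cdw} on convex curves bounds $\T_3^\times(A)$ by about $|A|^3|A+A+A|$. For a geometric progression both bounds lose a factor $|A|$. We remove this loss for the solutions which respect the labels.

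Let $A\subseteq\F^*$ and $|A|=n$. Fix a small $\delta$ and take $R,A',\theta$ from Proposition \ref{p:pieces}. From now on $n$ is large in terms of $\delta$, and $a\lesssim b$ means $a\le n^{O(\delta)}b$ with an absolute constant in the exponent. Put
$$
\Sigma=\kappa(A)|A+A|=Kn\,.
$$
Write $y\sim y'$ if $y,y'\in A'$ and $\theta(y)=\theta(y')$. The {\it class} of $(y,z)\in A'^2$ is the set of pairs $(yt,zt)$ with $yt\sim y$ and $zt\sim z$.

By a representation of an element we mean a way of writing it as $r's$ with $r'\in R$, $s\in A+A$. If $y+z\ne0$, let $w(y,z)$ be the largest integer $x\le n$ such that $r(y+z)$ has at least $x$ representations for at least $|R|/8$ elements $r\in R$. If $y+z=0$, put $w(y,z)=n$. Thus $w$ is symmetric and $1\le w\le n$.

\begin{lemma}\label{l:w}
Let $x>0$.

{\rm(i)} Every class contains at most $8n^\delta x$ pairs with $w\le x$.

{\rm(ii)} If $U,V\subseteq A'$ and $|U|,|V|\ge n^\delta\Sigma/x$, then $w>x$ on at most $o(|U||V|)$ pairs of $U\times V$, uniformly as $n\to\infty$.
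\end{lemma}

\begin{proof}
Both claims are trivial for $x\ge n$, so let $x<n$.

Suppose a class has $m$ pairs $(y,\lambda y)$ with $w\le x$, and let $i$ be the label of $y$. Then $\lambda\ne-1$. For each pair there are at least $|R|/4-|R|/8$ elements $r$ such that $ry\in B_i$ and $ry(1+\lambda)$ has at most $x$ representations. These give distinct representations of elements of $(1+\lambda)B_i$. Hence $m|R|/8\le x|B_i|$, which is (i).

In (ii) we have $|U|,|V|\ge n^\delta$, so pairs with zero sum are negligible. Suppose that $\beta|U||V|$ other pairs $(u,v)$ have $w>x$. Let $\Pi$ be the set of elements with more than $x$ representations, so that $|\Pi|\le|R||A+A|/x$. Put
$$
P=\{r(1,-u):r\in R,\,u\in U\},\qquad Q=\{r'(1,v):r'\in R,\,v\in V\}\,.
$$
The determinant of two such vectors is $rr'(u+v)$, and $N=|P||Q|\le n^{2J+2}$. There are at least $\beta N/64$ edges with both $r(u+v)$ and $r'(u+v)$ in $\Pi$. They meet at most
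$$
(|P|+|Q|)|\Pi|\le2Nn^{-\delta}/\kappa(A)
$$
fibres. Since $\kappa(A\cup(-A))\le2\kappa(A)$, Theorem \ref{t:det} with $c=\delta/(4J+4)$ gives $\beta^C\ll_\delta n^{-\delta/2}$.
\end{proof}

For $X\subseteq A'$ put $X_t=\{y\in X:yt\in X,\ yt\sim y\}$.

\begin{theorem}\label{t:E3}
Let $X\subseteq A'$ and $\Delta\ge1$. From the triples $(t,y,z)$ with $y,z\in X_t$ and $\Delta\le|X_t|<2\Delta$ one can select at least half, so that each pair $(y,z)$ occurs $\lesssim\Sigma/\Delta$ times. In particular,
\begin{equation}\label{f:E3}
\sum_t|A'_t|^3\lesssim n^2\Sigma\,.
\end{equation}
\end{theorem}

\begin{proof}
Select the triples with $w(yt,zt)\le n^\delta\Sigma/\Delta$. By Lemma \ref{l:w}(ii) with $U=V=tX_t$, almost all are selected. For fixed $(y,z)$ the pairs $(yt,zt)$ are distinct members of one class, so Lemma \ref{l:w}(i) gives the first claim. Take $X=A'$ and sum over dyadic $\Delta$ to get (\ref{f:E3}).
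\end{proof}

Let $T$ be the number of solutions of
\begin{equation}\label{f:six}
y_1y_2y_3=z_1z_2z_3,\qquad y_i\sim z_i\,.
\end{equation}
Call $(y,y',z)\in A'^3$ a {\it half} if $y\sim y'$, and call $(yz/y',\theta(z))$ its {\it value}. For a set $\mathcal H$ of halves let $D(\mathcal H)$ count the ordered pairs of its members with equal values. If $\mathcal H$ consists of all halves, then $D(\mathcal H)=T$.

\begin{theorem}\label{t:T3}
We have $T\lesssim n^3\Sigma$. Furthermore, let $G$ be a symmetric set of $gn^2$ pairs $y\sim y'$ in which each quotient occurs at most $2\Delta$ times, where $\Delta\ge K$. Then
\begin{equation}\label{f:sparse}
D(G\times A')\lesssim n^3\Sigma\,(g^5\Delta/K)^{1/16}.
\end{equation}
\end{theorem}

\begin{proof}
At first let $G$ be any symmetric set of $gn^2$ pairs $y\sim y'$. Let $\mathcal H(x)$ be the set of halves with $(y,y')\in G$ and $w(y',z)\le x$. Put $D(x)=D(\mathcal H(x))$ and $Z=n^3\Sigma$. Note that $D(x)=0$ for $x<1$, and $D(x)=D(G\times A')$ for $x\ge n$.

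Fix a value, and let $f(y)$ count the members of $\mathcal H(x)$ with this value and first entry $y$. Their pairs $(y',z)$ lie in one class, so $f(y)\le8n^\delta x$. As $|\mathcal H(x)|\le gn^3$, we get
\begin{equation}\label{f:R0}
D(x)\le8n^\delta gZx/K\,.
\end{equation}

Let $x'>0$. For each value, divide the elements $y$ into $O(\log n)$ sets according to the dyadic size of $f(y)$. Call a set small if it has fewer than $n^\delta\Sigma/x'$ elements. Consider the pairs of halves $(y,y',z)$, $(\tilde y,\tilde y',\tilde z)$ counted by $D(x)$.

The number of pairs with $y$ or $\tilde y$ in a small set is $O(n^{2\delta}\log n\cdot gZx/x')$. Among the others, $w(y,\tilde y)>x'$ holds for only $o(D(x))$ pairs, by Lemma \ref{l:w}(ii). For each remaining pair,
$$
(y',y,\tilde y)\qquad\mbox{and}\qquad(z,\tilde z,\tilde y')
$$
are halves with equal values, and the first belongs to $\mathcal H(x')$. By the Cauchy--Schwarz inequality,
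\begin{equation}\label{f:R1}
D(x)\le n^{3\delta}gZx/x'+2(D(x')T)^{1/2}.
\end{equation}

Take for $G$ the set of all pairs $y\sim y'$, and put $\epsilon=n^{4\delta}Z/T$. If $\epsilon<1$, then (\ref{f:R1}) and induction give $D(n^{i\delta})\le9\epsilon^{2^{-i}}T$ for $i\ge0$. For $i=\lceil1/\delta\rceil$ the left side is $T$. Hence $\epsilon\gg_\delta1$, and $T\lesssim Z$.

Now let $G$ be as in the second claim, and let $x\ge\Delta$. The value and the last entry of a half determine $y/y'$. So at most $2x$ members of $\mathcal H(x)$ have a given value and a given $z$. We can therefore group the elements $z$ dyadically as well, and repeat the argument for the pairs $(y,\tilde z)$ and $(\tilde y,z)$. With exceptional sets of the same size as before, both pairs have $w\le x'$. In that case $(y',y,\tilde z)$ and $(\tilde y',\tilde y,z)$ both belong to $\mathcal H(x')$ and have equal values. Thus
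\begin{equation}\label{f:R2}
D(x)\le n^{3\delta}gZx/x'+2D(x')\qquad(x\ge\Delta)\,.
\end{equation}

Put $d=(g^5\Delta/K)^{1/16}$, so that $d\ge g$, and let
$$
x_0=Kd^8/g,\qquad x_1=x_0d^4/g,\qquad x_2=x_1d^2/g,\qquad x_3=x_2d/g\,.
$$
Then $x_3d/g=\Delta$. By (\ref{f:R0}), $D(x_0)\lesssim d^8Z$. Three applications of (\ref{f:R1}) give $D(x_3)\lesssim dZ$, and (\ref{f:R2}) gives $D(\Delta)\lesssim dZ$. Finally, apply (\ref{f:R2}) at most $\lceil1/\delta\rceil$ more times with $x/x'=n^\delta$. We obtain $D(n)\lesssim(g+d)Z\lesssim dZ$.
\end{proof}

\section{Sums and products}

In the proofs below we may remove $0$ from $A$ and assume that $n$ is large. We keep the notation of the previous section and choose $\delta$ small in terms of $\eps$.

\begin{theorem}\label{t:sharp}
Let $\eps>0$, and let $A$ be a finite set of nonzero elements of any field. Then
$$
\kappa(A)\,|A+A|\,\min\{|AAA|,|A/A|\}\gg_\eps|A|^{3-\eps}.
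$$
\end{theorem}

\begin{proof}
By Proposition \ref{p:pieces}(b), the third map there takes $\lesssim|AAA|$ values on a set of $\gg n^3$ triples from $A'$. The Cauchy--Schwarz inequality gives $n^6/|AAA|\lesssim T\lesssim n^3\Sigma$.

Next apply Lemma \ref{l:w}(ii) with $U=V=A'$ and $x=2n^\delta K$. Together with Proposition \ref{p:pieces}(b), it gives $\gg n^2$ pairs with $w\le x$ lying in $\lesssim|A/A|$ classes. By Lemma \ref{l:w}(i), $n^2\lesssim K|A/A|$.
\end{proof}

To pass from $AAA$ to $AA$ we use the Katz--Koester transform \cite{kk} together with the third energy, following \cite{ss}. Popular products enter as popular sums do in \cite{rs}. The comparison with a six-variable count is the one made for convex sets in \cite{cdw}.

\begin{theorem}\label{t:main}
Let $\eps>0$, and let $A$ be a finite subset of any field. Then
$$
(\kappa(A)|A+A|)^{147}\,|AA|^{235}\gg_\eps|A|^{529-\eps}.
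$$
\end{theorem}

\begin{proof}
Put $|AA|=Mn$. We must show that $n^{147}\lesssim K^{147}M^{235}$.

Call $(x,y)\in A'^2$ {\it popular} if $xy=x_1y_1$ for at least $n^{1-\delta}/(1000M)$ pairs with $x_1\sim x$, $y_1\sim y$. By Proposition \ref{p:pieces}(b), at most $n^2/500$ pairs are unpopular. Let $X$ be the set of $y\in A'$ for which at most $n/8$ pairs $(x,y)$ are unpopular. Then $|X|\ge n/3$. For any $y,z\in X$ there are at least $n/4$ elements $x$ with $(x,y)$ and $(x,z)$ both popular.

For $\mathcal E\subseteq X^2$ consider all such triples $(x,y,z)$ with $(y,z)\in\mathcal E$. Define the {\it signature} of a triple to be
$$
(xy,\,xz,\,\theta(x),\theta(y),\theta(z))\,.
$$
Another triple with the same signature has the form $(x/t,yt,zt)$ with $x/t,y,z\in A'_t$. By (\ref{f:E3}) and the Cauchy--Schwarz inequality, the number of signatures is
\begin{equation}\label{f:sig}
\gtrsim|\mathcal E|^2/\Sigma\,.
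\end{equation}

Proposition \ref{p:pieces}(b) and the Cauchy--Schwarz inequality give $\gtrsim n^3/M$ solutions of $yz'=y'z$ in $X$ with $y\sim y'$, $z\sim z'$. In other words, $\sum_t|X_t|^2\gtrsim n^3/M$. Choose $\Delta$ so that the terms with $\Delta\le|X_t|<2\Delta$ contribute $\gtrsim n^3/M$. We apply (\ref{f:sig}) twice, once to the pairs $(y,z)$ and once to the pairs $(y,y')$.

By Theorem \ref{t:E3} and dyadic pigeonholing there are $m\lesssim\Sigma/\Delta$ and $\mathcal E\subseteq X^2$ such that $|\mathcal E|m\gtrsim n^3/M$ and the class of each pair in $\mathcal E$ has at least $m$ members. Given a signature, write $xy=x_1y_1$ and $xz=x_2z_2$ with the prescribed labels, and choose $(y_3,z_3)$ in the class of $(y,z)$. Then
$$
x_1y_1z_3=x_2y_3z_2
$$
is a solution of (\ref{f:six}), and it determines the signature. Hence
$$
\frac{|\mathcal E|^2}\Sigma\Big(\frac nM\Big)^2m\lesssim T\lesssim n^3\Sigma\,.
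$$
This gives $n^3\lesssim K^2M^4m$, and so
\begin{equation}\label{f:Delta}
\Delta\lesssim K^3M^4/n^2.
\end{equation}

Now let $G$ be the set of pairs $(y,yt)$ with $y\in X_t$ and $\Delta\le|X_t|<2\Delta$. It is symmetric. Writing $|G|=gn^2$, we have $g\Delta\gtrsim n/M$. Take $\mathcal E=G$. Given a signature, choose $x_1,y_1,x_2,z_2$ as before; this time $y_1\sim z_2$. Choose also one of the at least $\Delta$ pairs $(u,u')\in G$ with $u/u'=z/y$. Then $(u,u',x_1)$ and $(z_2,y_1,x_2)$ are halves with equal values, and they determine the signature. By the Cauchy--Schwarz inequality,
\begin{equation}\label{f:last}
\frac{g^2n^4}\Sigma\Big(\frac nM\Big)^2\Delta\lesssim\big(D(G\times A')\,T\big)^{1/2}.
\end{equation}

If $\Delta<K$, we bound the right side by $T$. This gives $n^3\lesssim K^2M^4\Delta\le K^3M^4$, which is more than we need. If $\Delta\ge K$, we use (\ref{f:sparse}) and raise (\ref{f:last}) to the power $32$, obtaining
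$$
g^{59}\Delta^{31}n^{32}\lesssim K^{63}M^{64}.
$$
Since $g\gtrsim n/(M\Delta)$, it follows that $n^{91}\lesssim K^{63}M^{123}\Delta^{28}$. Substituting (\ref{f:Delta}), we get $n^{147}\lesssim K^{147}M^{235}$.
\end{proof}

\begin{corollary}
Let $A$ be a finite subset of $\C$ or of $\F_q((t))$. Then
$$
\max\{|A+A|,|AA|\}\gg|A|^{529/382-\eps},\qquad
\max\{|A+A|,|AAA|\}\gg|A|^{3/2-\eps},
$$
where the constants depend only on $\eps$, and on $q$ in the second field.
\end{corollary}

\begin{remark}
We have not reached the inequality $|A+A||AA|\gg|A|^{3-\eps}$ suggested by Theorem \ref{t:sharp}. The obstacle is that Lemma \ref{l:w}(ii) concerns typical pairs, while a small product set makes quotients popular only on average. The refinement (\ref{f:sparse}) recovers a small part of this loss, about $2\cdot10^{-4}$ in the final exponent. Our results say nothing about finite fields, where $\kappa(A)=|A|$, and we give no values for the implied constants.
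\end{remark}

\end{document}
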